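\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rel}{\mathrm{rel}}
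\newcommand{\bb}{\mathsf{b}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\la}{\lambda}
\newcommand{\di}{\partial}

\title{Supersymmetric $W$-algebras associated with Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every finite irreducible Coxeter group we construct the $N=4$ supersymmetric $W$-algebra predicted by Bonetti, Meneghelli and Rastelli, as the kernel of one screening operator in a $\beta\gamma bc$ system. We prove that it is simple and is generated by the small $N=4$ superconformal algebra and the basic invariants of the group. As an application, we show that for a Weyl group it is the unique simple quotient of the chiral algebra of $N=4$ super Yang--Mills theory. That quotient is therefore the same for Langlands dual gauge groups.
\end{abstract}

\maketitle

\section{Introduction}

Extensions of the Virasoro algebra by fields of higher spin go back to Zamolodchikov~\cite{Z}. Their main source is the quantum Drinfeld--Sokolov reduction of Feigin and Frenkel~\cite{FF} and of Kac, Roan and Wakimoto~\cite{KRW}. A superspace version of the reduction was proposed by Madsen and Ragoucy~\cite{MR}. Molev, Ragoucy and Suh~\cite{MRS} developed it into a structure theory of supersymmetric $W$-algebras, with explicit generators and a Miura transformation for $\mathfrak{gl}(n+1|n)$. At generic level these algebras were described as kernels of screening operators by Song~\cite{S}, and the coset realization of the $N=2$ series was obtained in~\cite{CKLSS}.

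A second family of supersymmetric $W$-algebras arose from the correspondence between four-dimensional superconformal theories and vertex algebras~\cite{B+}. Its members are expected to exist only at isolated central charges, and in general no Drinfeld--Sokolov construction of them is known. Bonetti, Meneghelli and Rastelli~\cite{BMR} conjectured that there is such an algebra $\Wc_\Gamma$ for each reflection group $\Gamma$. Suppose that $\Gamma$ is a Coxeter group acting on $V$, of rank $r$ and with degrees $p_1,\dots,p_r$. Then $\Wc_\Gamma$ should be a simple extension of the small $N=4$ algebra with central charge $-3\sum_a(2p_a-1)$. It should be realized in $r$ copies of the $\beta\gamma bc$ system, with the fields $\beta_a$ playing the role of the basic invariants, and its associated variety should be $(V\oplus V^*)/\Gamma$. The rank one case is a theorem of Adamovi\'c~\cite{A}. The paper \cite{BMR} tests the conjecture for dihedral groups and some groups of rank three and four, and proposes a screening operator in low rank. For the symmetric groups, Arakawa, Kuwabara and M\"oller~\cite{AKM} used the Hilbert scheme of the plane to construct an $N=4$ algebra with the predicted free field realization and associated variety. As far as we know, the realization has remained open for the series $B_n$ and $D_n$ and for the exceptional groups of rank at least four, and simplicity has not been proved for any series of unbounded rank.

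In this paper we construct $\Wc_\Gamma$ for all finite irreducible Coxeter groups, crystallographic or not. We regard the $\beta\gamma bc$ system as the chiral de Rham complex~\cite{MSV} of $V/\Gamma$. A linear function on $V$ is a multivalued function on $V/\Gamma$, and its differential is our screening current. The main result is Theorem~\ref{thm:main}. It states that the kernel of the screening operator is a simple $N=4$ vertex algebra with the predicted central charge, and that it is generated by the $N=4$ algebra and the fields $\beta_a$. The $N=4$ generators are given by the closed formulas \eqref{gens}, which involve $\Gamma$ only through the product of its roots.

We then take $\Gamma$ to be the Weyl group of a simple Lie algebra $\g$. The chiral algebra of $N=4$ super Yang--Mills theory is defined in \cite{B+} as a BRST cohomology. We prove that $\Wc_\Gamma$ is its unique simple quotient (Theorem~\ref{thm:sym}). This gives a free field realization of that quotient for every gauge group. It also shows that the quotient satisfies the Montonen--Olive duality between types $B_n$ and $C_n$.

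Our coordinates follow the idea of Beem, Meneghelli and Rastelli~\cite{BeMR} that such algebras should be described by free fields on an open part of the Higgs branch, with symplectic fermions for the unbroken gauge fields. The last step in the proof of simplicity is a device familiar from the theory of invariant differential operators \cite{W,LS}. We do not prove the whole conjecture of \cite{BMR}. In particular, we do not determine the associated variety or prove finite strong generation; Corollary~\ref{cor:higgs} only gives a finite Poisson morphism from $(V\oplus V^*)/\Gamma$ to the associated variety. Reflection groups which are not real are not treated.

\section{Free fields on the space of orbits}

\subsection{Notation and basic definitions}
By a vertex algebra we mean a vertex superalgebra over $\C$. We write $\di$ for the translation operator, $a'=\di a$, and $[a_\la b]=\sum_{n\geqslant0}\la^n a_{(n)}b/n!$. Repeated indices are summed.

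Let $V$ be the complexification of a Euclidean space with orthonormal coordinates $x_1,\dots,x_r$, and set $\nabla_i=\di/\di x_i$ and $\nabla^2=\nabla_i\nabla_i$. Let $\Gamma$ be a finite irreducible reflection group of the Euclidean space. Then $\C[V]^\Gamma=\C[u_1,\dots,u_r]$, where the $u_a$ are homogeneous of degrees $2=p_1<p_2\leqslant\dots\leqslant p_r$ and $u_1=\frac12x\cdot x$. Let $\Delta$ be the product of real linear forms defining the reflection hyperplanes, one for each hyperplane. It is anti-invariant, it divides every anti-invariant polynomial, and it is proportional to $\det(\nabla_iu_a)$. Set
\[
\delta=\Delta^2,\qquad V^\circ=V\setminus\{\Delta=0\},\qquad
d_\Gamma=r+2\deg\Delta=\sum_a(2p_a-1).
\]
Let $\Phi_i$ and $\Phi_{ij}$ be the first and second partial derivatives of $\log\Delta$. They are regular on $V^\circ$, and
\begin{equation}\label{euler}
x_i\Phi_i=\deg\Delta,\qquad x_i\Phi_{ij}=-\Phi_j,\qquad \nabla^2\Delta=0.
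\end{equation}

Let $U$ be a smooth affine variety with \'etale coordinates $x_1,\dots,x_r$. Its {\em chiral de Rham complex} is the space
\[
\Omega(U)=\Oc(U)\otimes\C[\di^{n+1}x_i,\ \di^ny_i,\ \di^n\psi_i,\ \di^n\chi_i\mid n\geqslant0],
\]
where $x_i,y_i$ are even and $\psi_i,\chi_i$ are odd. Its operator products are given by Wick's theorem with the contractions
\[
y_i(z)\,x_j(w)\sim\frac{\delta_{ij}}{z-w},\qquad
\chi_i(z)\,\psi_j(w)\sim\frac{\delta_{ij}}{z-w}.
\]
Juxtaposition always denotes the supercommutative product of this polynomial algebra, that is, full normal ordering. The operator $Q=(y\cdot\psi)_{(0)}$ is the odd derivation which commutes with $\di$ and acts by
\[
x_i\mapsto\psi_i,\qquad \chi_i\mapsto y_i,\qquad \psi_i\mapsto0,\qquad y_i\mapsto0.
\]
The vertex algebra $\Omega(U)$ does not depend on the coordinates, in the following sense.

\begin{theorem}[{\cite[Sec.~3]{MSV}}]\label{thm:msv}
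Let $u_1,\dots,u_r$ be another system of \'etale coordinates on $U$. Then the elements
\[
\beta_a=u_a,\qquad \gamma_a=Qc_a,\qquad b_a=Qu_a,\qquad c_a=\frac{\di x_i}{\di u_a}\,\chi_i
\]
have the same operator products as $x_i,y_i,\psi_i,\chi_i$. They identify the vertex algebra built from the coordinates $u$ with the one built from $x$. These identifications are compatible with composition and with \'etale pullback.
\end{theorem}

Apply this to the basic invariants on $V^\circ$. The fields $\beta_a,\gamma_a,b_a,c_a$ are $\Gamma$-invariant and generate $r$ copies of the $\beta\gamma bc$ system,
\[
\Fc=\Omega(V/\Gamma)\ \subset\ \Omega(V^\circ/\Gamma)=\Omega(V^\circ)^\Gamma .
\]
For a reflection $s$ with hyperplane $\Pi$, let $U_s$ be the complement in $V$ of all the other reflection hyperplanes.

\begin{lemma}\label{lem:local}
An element of $\Omega(V^\circ)^\Gamma$ belongs to $\Fc$ if and only if it belongs to $\Omega(U_s/s)$ for every reflection $s$.
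\end{lemma}

\begin{proof}
The $u_a$ are \'etale coordinates on $U_s/s$. Write the element in these coordinates. It lies in $\Omega(U_s/s)$ exactly when its coefficient functions have no pole along $\Pi$. An invariant rational function without poles is a polynomial in the $u_a$.
\end{proof}

The algebra $\Omega(V^\circ)$ is graded by the {\em weight} $h$ and the {\em charge} $m$, with the values
\[
\begin{array}{c|ccccc}
&x_i&y_i&\psi_i&\chi_i&\di\\ \hline
h&1/2&1/2&1&0&1\\
m&1/2&-1/2&0&0&0
\end{array}
\]
It is also graded by the {\em fermion number}, which is $1$ on $\psi_i$ and $-1$ on $\chi_i$. The subalgebra $\Fc$ is graded. The fields $\beta_a,\gamma_a,b_a,c_a$ have the weights $p_a/2$, $1-p_a/2$, $(1+p_a)/2$, $(1-p_a)/2$, as in \cite{BMR}.

\subsection{The screening operator}
For a nonzero linear function $\ell$ on $V$ set
\[
S_\ell=(Q\ell)_{(0)}=\oint\frac{\di\ell}{\di u_a}\big(\beta(z)\big)\,b_a(z)\,\frac{dz}{2\pi i}.
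\]
In the linear coordinates $S_{x_i}=\di/\di\chi_i$. Hence the joint kernel of these operators in $\Omega(V^\circ)$ is the subalgebra $\Ac$ of elements which do not involve the undifferentiated $\chi_i$. We write $\Ac(V)$ for the subspace of $\Ac$ with polynomial coefficient functions. The algebra $\Ac$ has an automorphism $\theta$ which fixes $x_i$ and $y_i$ and acts by $\psi_i\mapsto\chi_i'$ and $\chi_i'\mapsto-\psi_i$.

\begin{definition}
The {\em supersymmetric $W$-algebra of $\Gamma$} is
\[
\Wc_\Gamma=\Fc\cap\operatorname{Ker}S_\ell .
\]
\end{definition}

Elements of $\Fc$ are invariant and the orbit of $\ell$ spans $V^*$. So $\Wc_\Gamma=\Fc\cap\Ac$, and the choice of $\ell$ is immaterial.

\subsection{Symbols}
The {\em order} of a monomial in $\Ac$ is the number of its factors of the form $\di^ny_i$ or $\di^n\chi_i$. The {\em symbol} $\sigma(w)$ of $w\in\Ac$ is its component of the highest order. Every contraction lowers the order by one. Hence the associated graded algebra $\gr\Ac$ is the polynomial superalgebra underlying $\Ac$, and $a_{(-1)}$ induces on it multiplication by $\sigma(a)$. For $n\geqslant0$ the operator $a_{(n)}$ induces the derivation given by single contractions with $\sigma(a)$. The symbols of the elements of a vertex subalgebra $\Bc\subset\Ac$ span a differential subalgebra $\gr\Bc\subset\gr\Ac$.

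\section{Superconformal currents}

Introduce the following elements of $\Ac^\Gamma$:
\begin{equation}\label{gens}
\begin{aligned}
E&=\tfrac12\,x\cdot x,\qquad J=x\cdot y-\Phi_ix_i',\qquad
K=\tfrac12\,y\cdot y-\Phi_iy_i'-\Phi_{ij}\psi_i\chi_j',\\
G&=x\cdot\psi,\qquad G_-=y\cdot\psi-\di(\Phi_i\psi_i),\qquad
\bar G=\theta G=x\cdot\chi',\qquad \bar G_-=\theta G_-,\\
L&=\tfrac12(x'\cdot y-x\cdot y')-\psi\cdot\chi'-\tfrac12\di(\Phi_ix_i').
\end{aligned}
\end{equation}
Note that $\theta K=K$. We will also need the operator
\[
\Lc=\tfrac12\nabla^2+\Phi_i\nabla_i=\tfrac12\,\Delta^{-1}\circ\nabla^2\circ\Delta
\]
on $\Oc(V^\circ)$; the two expressions agree by \eqref{euler}.

\begin{lemma}\label{lem:wick}
For $f\in\Oc(V^\circ)$ we have
\begin{align}
[K_\la f]&=(y_i+\Phi_i')\nabla_if+\la\,\Lc f,\label{Kf}\\
[K_\la E]&=J+\tfrac12d_\Gamma\la,\qquad [K_\la G]=G_-,\label{KE}\\
[G_{-\,\la}\bar G]&=\tfrac12d_\Gamma\la^2+\la J+\tfrac12\di J-L.\label{GG}
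\end{align}
Moreover, $G_{-(0)}=Q$, $J_{(0)}=2m$, $L_{(0)}=\di$, $L_{(1)}=h$, and
\[
J_{(1)}J=-d_\Gamma,\qquad L_{(3)}L=-\tfrac32d_\Gamma .
\]
\end{lemma}

\begin{proof}
We use Wick's theorem and \eqref{euler}. Formula \eqref{Kf} is immediate, and the first relation in \eqref{KE} is a special case. The three terms of $K$ contribute to $[K_\la G]$ the respective expressions
\[
y\cdot\psi,\qquad \la\Phi_i\psi_i+\Phi_i'\psi_i,\qquad
-\la\Phi_i\psi_i-\di(\Phi_i\psi_i)-\Phi_i'\psi_i .
\]
The two terms of $G_-$ contribute to \eqref{GG} the expressions
\[
\tfrac12r\la^2+\la\,x\cdot y+x\cdot y'+\psi\cdot\chi'
\qquad\text{and}\qquad \la^2\deg\Delta-\la\,\Phi_ix_i'.
\]
The element $\Phi_ix_i'$ is locally a total derivative, so its zero mode vanishes. Hence the listed modes of $G_-$, $J$ and $L$ are those of their quadratic parts. The quadratic part $L^0$ of $L$ has central charge $-3r$. The last two identities now follow from
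\[
[x\cdot y\,_\la\,\Phi_ix_i']=\la\deg\Delta,\qquad
[L^0{}_\la\,\Phi_ix_i']=(\di+\la)\Phi_ix_i'+\tfrac12\la^2\deg\Delta .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:reg}
All the elements \eqref{gens} belong to $\Wc_\Gamma$.
\end{proposition}

\begin{proof}
We have $E=\beta_1$ and $G=b_1$. By Lemma~\ref{lem:wick} and its image under $\theta$, it is enough to treat $\bar G$ and $K$. We have $K=QA$, where
\[
A=\tfrac12\,y\cdot\chi-\Phi_i\chi_i' .
\]
Since $Q$ preserves $\Fc$, it remains to show that $\bar G$ and $A$ lie in $\Fc$.

Suppose first that $r=1$. Then $\beta=x^2/2$, $b=x\psi$, $c=\chi/x$ and $\gamma=y/x-\psi\chi/x^2$. Wick's theorem gives
\[
\gamma_{(-1)}(x\chi)=y\chi+\frac{\chi'}{x}-\frac{3x'\chi}{x^2}
=y\chi-\frac{2\chi'}{x}+3c' .
\]
As $x\chi=2\beta c$, we obtain
\begin{equation}\label{rankone}
\tfrac12\,y\chi-\frac{\chi'}{x}=\beta\gamma c-\tfrac32c',\qquad
x\chi'=2\beta c'+\beta'c,
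\end{equation}
where the right hand sides are normally ordered in $\beta,\gamma,b,c$.

In general we apply Lemma~\ref{lem:local}. Choose orthonormal coordinates with $\Pi=\{x_1=0\}$, and use the coordinates $x_1^2/2,x_2,\dots,x_r$ on $U_s/s$. The polynomial $\Delta/x_1$ is $s$-invariant and invertible on $U_s$. Therefore $\Phi_j\in\Oc(U_s/s)$ for $j\geqslant2$, and $\Phi_1=1/x_1+x_1g$ with $g\in\Oc(U_s/s)$. Thus
\[
A=\Big(\tfrac12y_1\chi_1-\frac{\chi_1'}{x_1}\Big)-g\,x_1\chi_1'
+\sum_{j\geqslant2}\big(\tfrac12y_j\chi_j-\Phi_j\chi_j'\big).
\]
By \eqref{rankone}, every term lies in $\Omega(U_s/s)$, and so does $\bar G$.
\end{proof}

Let $\Uc\subset\Wc_\Gamma$ be the vertex subalgebra generated by $\C[V]^\Gamma$, $K$, $G$ and $\bar G$. It contains all the elements \eqref{gens} and is stable under $\theta$. We will prove that $\Uc=\Wc_\Gamma$.

\section{Structure of $\Wc_\Gamma$}

\subsection{Localization}
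We first show that $\Uc$ exhausts $\Ac^\Gamma$ away from the discriminant.

\begin{lemma}\label{lem:loc}
We have $\gr\Ac^\Gamma=(\gr\Uc)[\delta^{-1}]$. The operator $\delta_{(-1)}$ is injective on $\Ac$, and for each $w\in\Ac^\Gamma$ there is $N$ such that $(\delta_{(-1)})^Nw\in\Uc$.
\end{lemma}

\begin{proof}
The matrix $(\nabla_iu_a)$ is invertible on $V^\circ$. So $\gr\Ac$ is the polynomial superalgebra over $\Oc(V^\circ)$ in the invariant elements
\[
u_a',\qquad y\cdot\nabla u_a,\qquad \psi\cdot\nabla u_a,\qquad \chi'\cdot\nabla u_a
\]
and their derivatives. These are the symbols of the elements $u_a'$, $K_{(0)}u_a$, $G_{-(0)}u_a$ and $\bar G_{-(0)}u_a$ of $\Uc$. This proves the first claim. The operator $\delta_{(-1)}$ multiplies symbols by $\delta$, so it is injective. Given $w$, choose $N$ and $v\in\Uc$ with $\delta^N\sigma(w)=\sigma(v)$. Then $(\delta_{(-1)})^Nw-v$ has lower order than $w$, and the last claim follows by induction.
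\end{proof}

\subsection{Positivity of weights}
The algebra $\Fc$ has infinite-dimensional weight spaces, and in general it has fields of negative weight. We show that these disappear in the kernel. We start with rank one, where the result is due to Adamovi\'c~\cite{A}, and give a short proof in the form that we need.

\begin{lemma}\label{lem:one}
If $r=1$, then $\Wc_\Gamma=\Uc$ and $\gr\Wc_\Gamma\subset\Ac(V)$.
\end{lemma}

\begin{proof}
Here $d_\Gamma=3$, and \eqref{KE} gives
\[
[K_{(1)},E_{(-1)}]=J_{(0)}+\tfrac32 .
\]
So $E_{(-1)}$, $J_{(0)}+\frac32$ and $-K_{(1)}$ form an $\sll_2$-triple acting on $\Wc_\Gamma/\Uc$. Since $\delta$ is proportional to $E$, Lemma~\ref{lem:loc} shows that $E_{(-1)}$ is locally nilpotent on this quotient. The operator $K_{(1)}$ preserves $h-m$ and lowers $m$. For a fixed value of $h-m$ the charge is bounded below on $\Fc$, so $K_{(1)}$ is also locally nilpotent. Thus $\Wc_\Gamma/\Uc$ is an integrable $\sll_2$-module. The eigenvalues of $J_{(0)}+\frac32=2m+\frac32$ are not integers, so this module is zero.

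Next we check that $K_{(0)}$ is locally nilpotent on $\Uc$. Applying $Q$ to \eqref{rankone} gives
\begin{equation}\label{Kone}
K=\beta\gamma^2+\gamma\,bc-\tfrac32\gamma' .
\end{equation}
The simple poles in $K(z)K(w)$ from single contractions cancel. The remaining singular terms add up to $\frac32(\gamma(z)-\gamma(w))^2/(z-w)^2$, which is regular. Hence $[K_\la K]=0$. It follows that $K_{(n)}J=K_{(0)}K_{(n)}E=0$ for $n\geqslant1$, so that $K_{(0)}J=-J_{(0)}K=2K$ and $K_{(0)}^3E=0$. Also $K_{(0)}b=\gamma b$ and $K_{(0)}\gamma=-\gamma^2$, which gives $K_{(0)}^2G=0$. Applying $\theta$ we get $K_{(0)}^2\bar G=0$. The derivation $K_{(0)}$ is nilpotent on the generators of $\Uc$, so it is locally nilpotent.

On symbols, $K_{(0)}$ induces the derivation $D=\sum_n\di^ny\,\frac{\di}{\di(\di^nx)}$, which raises the order by one. Therefore $D$ is nilpotent on $\sigma(w)$ for each $w\in\Uc$. If $\sigma(w)$ had a pole at $x=0$ with leading term $x^{-l}P$, then $D\sigma(w)$ would have the leading term $-l\,x^{-l-1}yP$. By induction no power of $D$ could annihilate $\sigma(w)$, a contradiction.
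\end{proof}

\begin{proposition}\label{prop:symb}
For every $\Gamma$ we have $\gr\Wc_\Gamma\subset\Ac(V)^\Gamma$.
\end{proposition}

\begin{proof}
Let $w\in\Wc_\Gamma$, and let $s$ be a reflection with hyperplane $\Pi=\{x_1=0\}$. Put $f=\Delta/x_1$. We have $w\in\Omega(U_s/s)$, and $U_s/s$ is obtained from $V/s$ by inverting $f$. In the coordinates $x_1^2/2,x_2,\dots,x_r$, the operator $f_{(-1)}$ is the sum of multiplication by $f$ and a commuting locally nilpotent operator with polynomial coefficients. Hence for large $N$
\[
(f_{(-1)})^Nw\in\Omega(V/s)\cap\Ac=\Wc_{\langle s\rangle}\otimes\Ac(\Pi),
\]
where $\Wc_{\langle s\rangle}$ is the rank one algebra in the variable $x_1$. By Lemma~\ref{lem:one}, the symbol $f^N\sigma(w)$ of this element has no pole along $\Pi$. So $\sigma(w)$ has no pole along any reflection hyperplane.
\end{proof}

\begin{corollary}\label{cor:low}
\begin{enumerate}
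\item The weight spaces of $\Wc_\Gamma$ are finite-dimensional, and $h\geqslant|m|$ on $\Wc_\Gamma$.
\item The elements with $h=m$ form the algebra $\C[V]^\Gamma$. There are no nonzero odd elements with $h=|m|$.
\item The spaces of weights $0$, $\frac12$ and $1$ are $\C$, $0$ and the span of $E,J,K$, respectively.
\item There are no nonzero elements of fermion number $\pm2$ and weight at most $2$.
\end{enumerate}
\end{corollary}

\begin{proof}
Passing to symbols preserves all three gradings. The generators $x_i,y_i,\psi_i,\chi_i'$ of $\Ac(V)$ have positive weights. The monomials with $h=m$ involve only the $x_i$, and those with $h=-m$ only the $y_i$. This gives (1) and (2). For (3) and (4) we use that $V^\Gamma=0$, $(\Lambda^2V)^\Gamma=0$ and $\dim(S^2V)^\Gamma=1$.
\end{proof}

\begin{proposition}\label{prop:n4}
The elements \eqref{gens} satisfy the relations of the small $N=4$ superconformal algebra with central charge $-3d_\Gamma$.
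\end{proposition}

\begin{proof}
We use Lemma~\ref{lem:wick} and Corollary~\ref{cor:low} throughout. The products $E_{(n)}E$ and $K_{(n)}K$ for $n\geqslant0$, as well as $J_{(1)}E$ and $J_{(1)}K$, have $h<|m|$ and so vanish. Thus $E,J,-K$ are $\sll_2$ currents of level $-d_\Gamma/2$.

The products $L_{(2)}E$ and $L_{(2)}K$ vanish for the same reason. Hence $L_{(2)}$ commutes with $K_{(0)}$, and $L_{(2)}J=K_{(0)}L_{(2)}E=0$. Skew-symmetry gives $L_{(2)}L=0$, because $L_{(3)}L$ is a scalar. So $L$ is a conformal vector with central charge $-3d_\Gamma$, and the currents are primary.

We have $E_{(0)}G=0$ and $K_{(0)}G=G_-$. The element $K_{(0)}G_-$ is odd with $h=-m$, so it is zero. Thus $(G,G_-)$ is an $\sll_2$-doublet, and by applying $\theta$ so is $(\bar G,\bar G_-)$. These four fields are primary for $L$ and for the currents, since there are no elements of weight $\frac12$. Brackets within a doublet vanish by Corollary~\ref{cor:low}(4).

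Finally, $G_-\otimes\bar G$ generates the tensor product of the two doublets as an $\sll_2$-module. All brackets between the doublets are therefore determined by \eqref{GG}. Up to the sign of $G_-$, this is the corresponding relation of the $N=4$ algebra.
\end{proof}

\subsection{Simplicity and generators}

\begin{proposition}\label{prop:simple}
The vertex algebra $\Uc$ is simple.
\end{proposition}

\begin{proof}
Let $I\subset\Uc$ be a nonzero ideal. We first show that $I$ contains a power of $\delta$. Let $\mathcal I$ be the ideal of $\gr\Ac$ generated by $\gr I$. It is stable under the derivations induced by the modes $a_{(n)}$ with $a\in\Uc$ and $n\geqslant0$.

For $a=u_b$ this derivation is a nonzero multiple of
\[
\nabla_iu_b\,\frac{\di}{\di(\di^ny_i)},
\]
plus a combination of derivatives with respect to the variables $\di^ky_i$ with $k>n$. The matrix $(\nabla_iu_b)$ is invertible, and a given element of $\mathcal I$ involves finitely many variables. Descending induction on $n$ shows that $\mathcal I$ is stable under all derivatives with respect to the $\di^ny_i$. Now repeat the argument with the elements of $\Uc$ whose symbols are $\psi\cdot\nabla u_b$, $\chi'\cdot\nabla u_b$ and $y\cdot\nabla u_b$. Modulo the derivatives already obtained, they give in the same way the derivatives with respect to all $\di^{n+1}\chi_i$, $\di^n\psi_i$ and $\di^nx_i$, where $n\geqslant0$.

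A nonzero ideal of $\gr\Ac$ which is stable under all partial derivatives contains $1$. Write $1=\sum_ja_j\sigma_j$ with $a_j\in\gr\Ac$ and $\sigma_j\in\gr I$. Average over $\Gamma$ and clear denominators by Lemma~\ref{lem:loc}. We get $\delta^N\in\gr I$ for some $N$. Since $\delta^N$ has order zero, it lies in $I$.

The space $\mathfrak a=I\cap\C[V]^\Gamma$ is stable under multiplication by invariants. By \eqref{Kf} it is also stable under $K_{(1)}=\Lc$. If $g$ is a homogeneous invariant of degree $k$, regarded as a multiplication operator, then
\[
(\operatorname{ad}\Lc)^k(g)=k!\;\Delta^{-1}\circ g(\nabla)\circ\Delta .
\]
Hence this operator preserves $\mathfrak a$. Take $g=\delta^N$ and apply the operator to $\delta^N\in\mathfrak a$. The polynomial $\delta^N(\nabla)\,\Delta^{2N+1}$ is anti-invariant of degree $\deg\Delta$, so it equals $t\Delta$ with $t\in\C$, and $t\in\mathfrak a$. Since $\Delta$ has real coefficients,
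\[
t\,\Delta(\nabla)\Delta=\Delta^{2N+1}(\nabla)\,\Delta^{2N+1}>0 .
\]
Thus $t\ne0$ and $I=\Uc$.
\end{proof}

We will use the following theorem of Li~\cite{L}; see \cite{KMP} for the setting of superalgebras with half-integer weights. Suppose that a conformal vertex algebra $\Bc$ has nonnegative weights and finite-dimensional weight spaces, with $\Bc_0=\C$ and $L_{(2)}\Bc_1=0$. Then $\Bc$ has an invariant bilinear form with $(1,1)=1$, for which different weight spaces are orthogonal.

\begin{proposition}\label{prop:max}
Let $\Bc$ be a vertex algebra with $\Uc\subset\Bc\subset\Ac^\Gamma$. Suppose that $\Bc$ has nonnegative weights and finite-dimensional weight spaces, that $\Bc_0=\C$, and that $\Bc_1$ is spanned by $E,J,K$. Then $\Bc=\Uc$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:n4}, $L$ is a conformal vector of $\Bc$ and Li's theorem applies. Since $L\in\Uc$, the orthogonal complement $\Uc^\perp\subset\Bc$ is a $\Uc$-submodule. Its intersection with $\Uc$ is an ideal which does not contain $1$, so it is zero by Proposition~\ref{prop:simple}. Therefore $\Bc=\Uc\oplus\Uc^\perp$. If $w\in\Uc^\perp$, then by Lemma~\ref{lem:loc} we have $(\delta_{(-1)})^Nw\in\Uc\cap\Uc^\perp=0$ for large $N$. As $\delta_{(-1)}$ is injective, $w=0$.
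\end{proof}

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a finite irreducible Coxeter group with degrees $p_1,\dots,p_r$. The kernel $\Wc_\Gamma$ of the screening operator in $r$ copies of the $\beta\gamma bc$ system has the following properties.
\begin{enumerate}
\item It is a simple conformal vertex algebra with nonnegative weights and finite-dimensional weight spaces, and its weight zero subspace is $\C$.
\item The elements \eqref{gens} define in it a small $N=4$ superconformal structure with central charge $-3\sum_a(2p_a-1)$.
\item It is generated by these elements and by $\beta_2,\dots,\beta_r$.
\item Its chiral ring, formed by the elements with $h=m$, is $\C[V]^\Gamma$. The basic invariants can be chosen so that each $\beta_a$ with $a\geqslant2$ is an $N=4$ primary field whose weight and $\sll_2$-spin both equal $p_a/2$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Corollary~\ref{cor:low}, Proposition~\ref{prop:max} applies to $\Bc=\Wc_\Gamma$. Thus $\Wc_\Gamma=\Uc$, and (1), (2), (3) follow from Propositions~\ref{prop:simple} and~\ref{prop:n4}. The first claim in (4) is Corollary~\ref{cor:low}(2).

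On invariants of degree $k$ the commutator $[\Lc,E]$ acts as the positive number $k+d_\Gamma/2$. By the representation theory of $\sll_2$, we have $\C[V]^\Gamma=\operatorname{Ker}\Lc\oplus E\,\C[V]^\Gamma$. For $a\geqslant2$, replace $u_a$ by its component in $\operatorname{Ker}\Lc$. This changes $u_a$ by a decomposable invariant, so we still have a system of basic invariants, and now $K_{(1)}\beta_a=0$.

The fields $E,G,\bar G$ have no contractions with $\beta_a$. Every other weight-lowering mode of a field in \eqref{gens} sends $\beta_a$ to an element with $h<m$, or to an odd element with $h=m$. All such elements vanish. Finally, $K_{(0)}^{p_a+1}\beta_a=0$, since this element has $h<|m|$.
\end{proof}

Let $R_\Gamma$ be the quotient of $\Wc_\Gamma$ by the span of all $a_{(-2)}b$. It is a Poisson superalgebra whose reduced spectrum is the associated variety. We identify $V^*$ with $V$ and use $y_1,\dots,y_r$ as coordinates on it.

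\begin{corollary}\label{cor:higgs}
Setting all derivatives and all fermions to zero defines a Poisson homomorphism $R_\Gamma\to\C[V\oplus V^*]^\Gamma$. The target is a finite module over the image, and the map is surjective in types $A$ and $B$.
\end{corollary}

\begin{proof}
By Wick's theorem, this substitution $\pi\colon\Ac\to\Oc(V^\circ)[y]$ kills $(-2)$-products. It takes $(-1)$-products to products and $(0)$-products to Poisson brackets. Let $w\in\Wc_\Gamma$ be homogeneous with $\pi(w)\ne0$. Then $\pi(w)$ has order $h-m$, and all other monomials of $w$ have lower order. So $\pi(w)=\sigma(w)$, which is a polynomial by Proposition~\ref{prop:symb}.

The image contains $\C[V]^\Gamma$ and is stable under the bracket with $\pi(K)$, which is the operator $y\cdot\nabla$. It therefore contains all polarizations of invariants, and in particular $\C[V^*]^\Gamma$. This gives finiteness. In types $A$ and $B$ the invariants are generated by sums of the form $\sum_ix_i^ky_i^l$, and these are polarizations of power sums.
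\end{proof}

\section{BRST cohomology for Weyl groups}

Let $\g$ be a simple Lie algebra with Cartan subalgebra $V$ and Weyl group $\Gamma$. Extend the form on $V$ to an invariant form $(\,|\,)$ on $\g$. Let $\mathbf G$ be the adjoint group and $\mathbf T$ its maximal torus with Lie algebra $V$. Consider the vertex algebra $\Cc$ generated by $\g$-valued even fields $X,Y$ and odd fields $\bb,\cc$. In an orthonormal basis their contractions are
\[
Y_a(z)X_b(w)\sim\frac{\delta_{ab}}{z-w},\qquad
\bb_a(z)\cc_b(w)\sim\frac{\delta_{ab}}{z-w}.
\]
We grade $X,Y,\bb,\cc$ in the same way as $x,y,\psi,\chi$.

The BRST differential $Q_\g$ is the zero mode of the standard combination of $(\cc\,|[X,Y])$ and $(\bb\,|[\cc,\cc])$. The relative subcomplex $\Cc_\rel$ consists of the $\mathbf G$-invariant elements which do not involve the undifferentiated $\cc$. The {\em chiral algebra of $N=4$ super Yang--Mills theory} is the conformal vertex algebra
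\[
\Vc_\g=H(\Cc_\rel,Q_\g).
\]
Invariant polynomials in $X$ are cocycles, and so are the $N=4$ generators
\[
K_\g=\tfrac12(Y|Y),\qquad (X|\bb),\qquad (X|\cc'),\qquad (Y|\bb),\qquad (Y|\cc');
\]
see \cite[Sec.~5]{B+}.

The map $\mathbf G/\mathbf T\times V^\circ\to\g$ given by $(g\mathbf T,x)\mapsto\operatorname{Ad}_gx$ is a Galois covering of the regular semisimple locus, with group $\Gamma$. Define $\widetilde\Cc_\rel$ in the same way as $\Cc_\rel$, allowing all regular functions on this covering as coefficients. It is a complex containing $\Cc_\rel$.

The coordinates $x_i$ on $V^\circ$ are now $\mathbf G$-invariant functions of $X$. Their gradients are $e_i=\operatorname{Ad}_gv_i$, where $v_1,\dots,v_r$ is the orthonormal basis of $V$. Let $M_i\in\operatorname{End}\g$ be the Hessian of $x_i$. At a point $X=x\in V^\circ$ it vanishes on $V$ and acts on the root space $\g_\alpha$ as the scalar $\alpha(v_i)/\alpha(x)$. Therefore
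\begin{equation}\label{hess}
M_ie_j=0,\qquad [M_i,M_j]=0,\qquad \tr M_i=2\Phi_i,\qquad \tr M_iM_j=-2\Phi_{ij}.
\end{equation}

\begin{lemma}\label{lem:ab}
The assignment
\[
x_i\mapsto x_i,\qquad y_i\mapsto(e_i|Y)-\Phi_i',\qquad
\psi_i\mapsto(e_i|\bb),\qquad \chi_i'\mapsto(e_i|\cc')
\]
defines a $\Gamma$-equivariant isomorphism of graded vertex algebras $\Ac\to H(\widetilde\Cc_\rel,Q_\g)$.
\end{lemma}

\begin{proof}
Functions on $V^\circ$ are cocycles. The elements $(e_i|Y)$, $(e_i|\bb)$ and $(e_i|\cc')$ are obtained from $x_i$ by the zero modes of $K_\g$, $(Y|\bb)$ and $(Y|\cc')$, so they are cocycles too.

We check the operator products using \eqref{hess}. The field $(e_i|Y)$ acts on functions on $V^\circ$ as $\nabla_i$, and it commutes with $(e_j|\bb)$ and $(e_j|\cc')$. Since $(e_i|e_j)=\delta_{ij}$ and $(\di e_i|e_j)=0$, we have $[(e_i|\bb)_\la(e_j|\cc')]=\delta_{ij}\la$. In the product of $(e_i|Y)$ and $(e_j|Y)$ only the double contraction is singular, and it gives
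\[
[(e_i|Y)_\la(e_j|Y)]=-\la\tr M_iM_j-\tr(\di M_i)M_j=2\la\Phi_{ij}+\di\Phi_{ij}.
\]
For the last equality, note that the variation of $M_i$ along an orbit is a commutator with $M_i$ and does not contribute. The variation along $V$ is symmetric in $i$ and $j$. The terms $-\Phi_i'$ in the images of the $y_i$ cancel this bracket. So we obtain a homomorphism from $\Ac$ to the cocycles, and it is clearly equivariant and graded.

It remains to prove that this map is a quasi-isomorphism. Filter $\widetilde\Cc_\rel$ by the number of factors $\di^nY$ and $\di^n\bb$. Terms of $Q_\g$ with several contractions lower this number, so the associated graded differential is the classical BRST derivation. Restriction to $\{\mathbf T\}\times V^\circ$ identifies the graded complex with the $\mathbf T$-invariants in
\[
\Oc(V^\circ)\otimes\C[\di^{n+1}X,\ \di^nY,\ \di^n\bb,\ \di^{n+1}\cc\mid n\geqslant0],
\]
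and the differential is linear over $\Oc(V^\circ)$. Now filter by the degree in the displayed variables. Up to signs, the linear part of the differential is
\[
\di^{n+1}X\mapsto[x,\di^{n+1}\cc],\qquad \di^n\bb\mapsto[x,\di^nY].
\]
As $x$ is regular, it pairs off all the root components. Its cohomology is thus the polynomial algebra over $\Oc(V^\circ)$ in the Cartan components. These components are exactly the leading terms of the images of $\di^{n+1}x_i$, $\di^ny_i$, $\di^n\psi_i$ and $\di^{n+1}\chi_i$. Both filtrations are finite for each value of $h-m$, so the map is a quasi-isomorphism.
\end{proof}

Composing the map induced by $\Cc_\rel\subset\widetilde\Cc_\rel$ with the inverse of this isomorphism, we get a homomorphism $\rho\colon\Vc_\g\to\Ac^\Gamma$.

\begin{theorem}\label{thm:sym}
The image of $\rho$ is $\Wc_\Gamma$. Hence $\Wc_\Gamma$ is the unique simple quotient of $\Vc_\g$, and this quotient depends only on the Weyl group of $\g$.
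\end{theorem}

\begin{proof}
By Chevalley's theorem, the image contains $\C[V]^\Gamma$. Since $X=x_ie_i$, the map $\rho$ sends $(X|\bb)$ to $G$ and $(X|\cc')$ to $\bar G$. We claim that $Z=\rho(K_\g)-K$ is zero.

We have $[K_{\g\,\la}x_i]=(e_i|Y)+\la\Phi_i$. By \eqref{Kf} this agrees with $[K_\la x_i]$, so $Z$ does not involve the $y_i$ or their derivatives. As $Z$ has $h-m=2$ and fermion number zero, it has the form
\[
Z=A_{ij}x_i'x_j'+B_ix_i''+C_{ij}\psi_i\chi_j'
\]
with coefficients in $\Oc(V^\circ)$ and $A_{ij}=A_{ji}$.

The Laplacian of $e_i$ on $\g$ is the gradient of $\tr M_i$, which is $2\Phi_{ij}e_j$. Hence $K_{\g(1)}(e_i|\bb)=\Phi_{ij}(e_j|\bb)$. On the other hand $K_{(1)}\psi_i=\Phi_{ij}\psi_j$. So $Z_{(1)}\psi_i=0$, which gives $C_{ij}=0$.

Each of the fields $K$ and $K_\g$ commutes with itself. So for $n\geqslant1$ we have $K_{(n)}K_{(0)}x_j=K_{(0)}K_{(n)}x_j$, and likewise for $K_\g$. The right hand sides involve only the action on functions, where the two fields agree. Therefore $Z_{(n)}(y_j+\Phi_j')=0$ for $n\geqslant1$. Taking $n=2$ gives $B_j=0$, and then $n=1$ gives $A_{ij}=0$. This proves the claim, so the image of $\rho$ contains $\Uc$.

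The complex $\Cc_\rel$ has nonnegative weights and finite-dimensional weight spaces. Its weight zero subspace is $\C$, and its weight one subspace is spanned by $(X|X)$, $(X|Y)$ and $(Y|Y)$. Thus the image of $\rho$ satisfies the conditions of Proposition~\ref{prop:max}, and it equals $\Uc=\Wc_\Gamma$. Finally, every proper ideal of $\Vc_\g$ is graded and lies in positive weights. So $\Vc_\g$ has a unique maximal ideal, and by Theorem~\ref{thm:main} it is the kernel of $\rho$.
\end{proof}

We make no claim about whether $\rho$ is injective.

\begin{example}
Let $\Gamma$ be of type $B_n$, so that $p_a=2a$ and
\[
\Delta=x_1\cdots x_n\prod_{i<j}(x_i^2-x_j^2).
\]
Then $\Wc_\Gamma$ is the kernel of $\oint\psi_1(z)\,dz$ in $n$ copies of the $\beta\gamma bc$ system. It has central charge $-3n(2n+1)$. It is generated by the fields \eqref{gens} and the power sums $x_1^{2a}+\dots+x_n^{2a}$ with $2\leqslant a\leqslant n$. By Theorem~\ref{thm:sym}, it is the simple quotient of both $\Vc_{\mathfrak{so}(2n+1)}$ and $\Vc_{\mathfrak{sp}(2n)}$. For $n=1$, formula \eqref{Kone} recovers Adamovi\'c's realization~\cite{A} of the simple $N=4$ algebra with central charge $-9$.
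\qed
\end{example}

\begin{thebibliography}{99}

\bibitem{A} D.~Adamovi\'c, {\em A realization of certain modules for the $N=4$ superconformal algebra and the affine Lie algebra $A_2^{(1)}$}, Transform. Groups {\bf 21} (2016), 299--327.

\bibitem{AKM} T.~Arakawa, T.~Kuwabara and S.~M\"oller, {\em Hilbert schemes of points in the plane and quasi-lisse vertex superalgebras with $\mathcal N=4$ symmetry}, arXiv:2309.17308.

\bibitem{B+} C.~Beem, M.~Lemos, P.~Liendo, W.~Peelaers, L.~Rastelli and B.~C.~van Rees, {\em Infinite chiral symmetry in four dimensions}, Comm. Math. Phys. {\bf 336} (2015), 1359--1433.

\bibitem{BeMR} C.~Beem, C.~Meneghelli and L.~Rastelli, {\em Free field realizations from the Higgs branch}, J. High Energy Phys. (2019), no.~9, 058.

\bibitem{BMR} F.~Bonetti, C.~Meneghelli and L.~Rastelli, {\em VOAs labelled by complex reflection groups and $4d$ SCFTs}, J. High Energy Phys. (2019), no.~5, 155.

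\bibitem{CKLSS} T.~Creutzig, V.~Kovalchuk, A.~R.~Linshaw, A.~Song and U.~R.~Suh, {\em Universal $2$-parameter $\mathcal N=2$ supersymmetric $\mathcal W_\infty$-algebra}, arXiv:2604.20750.

\bibitem{FF} B.~Feigin and E.~Frenkel, {\em Quantization of the Drinfeld--Sokolov reduction}, Phys. Lett. B {\bf 246} (1990), 75--81.

\bibitem{KMP} V.~G.~Kac, P.~M\"oseneder Frajria and P.~Papi, {\em Invariant Hermitian forms on vertex algebras}, Commun. Contemp. Math. {\bf 24} (2022), 2150059.

\bibitem{KRW} V.~Kac, S.-S.~Roan and M.~Wakimoto, {\em Quantum reduction for affine superalgebras}, Comm. Math. Phys. {\bf 241} (2003), 307--342.

\bibitem{LS} T.~Levasseur and J.~T.~Stafford, {\em Invariant differential operators and an homomorphism of Harish-Chandra}, J. Amer. Math. Soc. {\bf 8} (1995), 365--372.

\bibitem{L} H.~Li, {\em Symmetric invariant bilinear forms on vertex operator algebras}, J. Pure Appl. Algebra {\bf 96} (1994), 279--297.

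\bibitem{MR} J.~O.~Madsen and E.~Ragoucy, {\em Quantum Hamiltonian reduction in superspace formalism}, Nuclear Phys. B {\bf 429} (1994), 277--290.

\bibitem{MSV} F.~Malikov, V.~Schechtman and A.~Vaintrob, {\em Chiral de Rham complex}, Comm. Math. Phys. {\bf 204} (1999), 439--473.

\bibitem{MRS} A.~Molev, E.~Ragoucy and U.~R.~Suh, {\em Supersymmetric $W$-algebras}, arXiv:1901.06557.

\bibitem{S} A.~Song, {\em Free field realization of supersymmetric $W$-algebras}, arXiv:2404.05275.

\bibitem{W} N.~R.~Wallach, {\em Invariant differential operators on a reductive Lie algebra and Weyl group representations}, J. Amer. Math. Soc. {\bf 6} (1993), 779--816.

\bibitem{Z} A.~B.~Zamolodchikov, {\em Infinite additional symmetries in two-dimensional conformal quantum field theory}, Theoret. Math. Phys. {\bf 65} (1985), 1205--1213.

\end{thebibliography}

\end{document}
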